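\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\mm}{\mathbf m}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
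\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The section conjecture over number fields]
{The section conjecture over number fields for a dense set of
pointed hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\geq2$ and $n\geq1$. We show that the $n$-pointed hyperelliptic
curves of genus $g$ that satisfy Grothendieck's section conjecture over a
number field are Zariski dense in their moduli space. For $g=2$ this space
is all of $\mathcal M_{2,n}$. The curves we construct have absolutely
simple Jacobians, in which the marked points are independent, so the
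Mordell--Weil rank can be arbitrarily large compared with the genus.
We also prove a comparison theorem for every proper hyperbolic curve over
every number field: a Galois section is determined by its geometrically
pro-$\ell$ quotient, for any one prime $\ell$. The comparison comes from
the trace formula on configuration spaces over prime fields and a rigidity
theorem for permutations that preserve power residue symbols. Over
suitable fields it reduces the section conjecture to a Chabauty argument at
a single $2$-adic place. OpenAI's theorem on $p$-adic sections supplies the
local points of a section.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

We establish Grothendieck's section conjecture over number fields for a
Zariski dense set of pointed hyperelliptic curves, in every genus and with
any number of markings. Behind this is a theorem about all proper
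hyperbolic curves over number fields: two Galois sections that agree on
the pro-$\ell$ fundamental group, for one prime $\ell$, agree on the full
fundamental group.

The section conjecture says that every splitting of the arithmetic
fundamental group of such a curve comes from a rational point. A splitting
is now known to determine a point over each nonarchimedean completion, and
the problem is to show that these local points come from one global point.
When the Jacobian has no factor of rank zero, the usual tool is Chabauty's
method. It works at one prime and says nothing about the local points at
the other primes. The question is how to carry information from one prime
to the rest.

Let $K$ be a number field with absolute Galois group $G_K$. Let $X/K$ be a
smooth proper geometrically connected curve of genus $g\geq2$, with
Jacobian $J$. Put $\Delta=\pi_1(X_{\bar K})$, and let $N$ be its maximal
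pro-$\ell$ quotient. There are exact sequences
\[
 1\longrightarrow\Delta\longrightarrow\pi_1(X)\longrightarrow G_K
 \longrightarrow1,\qquad
 1\longrightarrow N\longrightarrow E_\ell(X)\longrightarrow G_K
 \longrightarrow1,
\]
the second being a quotient of the first. Their continuous sections, up to
conjugation by the kernel, form sets $\Sec_K(\Delta)$ and $\Sec_K(N)$.
Let $\cH_{g,n}$ be the moduli space of hyperelliptic curves of genus $g$
with $n$ distinct ordered points, so that $\cH_{2,n}=\cM_{2,n}$. The
hyperelliptic involution is denoted by $\iota$.

\begin{theorem*}[Main theorem]\leavevmode
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Let $g\geq2$ and $n\geq1$. There is a Zariski dense subset of
$\cH_{g,n}(\bar\Q)$ each of whose points has a model $(X;P_1,\ldots,P_n)$
over a number field $K$ for which
\[
 X(K)\longrightarrow\Sec_K(\Delta)
\]
is a bijection. The set $X(K)$ consists of the $2g+2$ Weierstrass points
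and the $2n$ points $P_l,\iota P_l$. The classes $P_l-\iota P_l$ are
linearly independent in $J(K)$, and $\End(J_{\bar K})=\Z$. The degree of
$K$ depends only on $g$ and $n$.
\item For every number field $K$, every smooth proper geometrically
connected curve $X/K$ of genus at least two, and every prime $\ell$, the
map
\[
 \Sec_K(\Delta)\longrightarrow\Sec_K(N)
\]
is injective. In particular, a section comes from a rational point if and
only if its geometrically pro-$\ell$ quotient does.
\end{enumerate}
\end{theorem*}

These are Theorems~\ref{thm:density} and~\ref{thm:comparison}. Both use the
$p$-adic section conjecture, proved in the preprint \cite{OpenAI}. It is
needed only to know that a section comes from a point at each finite
place. Without it, our proofs give the same statements for the sections
that have this property.

Luo and Watanabe \cite{LW}, building on work of Hain \cite{Hain}, proved
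the section conjecture for the generic $n$-pointed curve of genus
$g\geq3$, whose base field is the function field of $\cM_{g,n}$. They
classify unipotent sections first, then pro-$\ell$ sections, then profinite
ones, using the monodromy obtained by moving the markings. Part~(A) is a
counterpart of their theorem at closed points of the hyperelliptic locus.
Part~(B) makes the passage from pro-$\ell$ to profinite sections over a
number field, where there is no geometric monodromy to use.

Over number fields, the conjecture is deduced in \cite{OpenAI} from
Stoll's work \cite{StollDescent} for curves with a nonconstant map to an
abelian variety of rank zero whose Tate--Shafarevich group has trivial
divisible part. It has also been proved for the Fermat curves over $\Q$
\cite{Fermat}. Betts, Kumpitsch and L\"udtke \cite{BKL} showed that the
locally geometric sections of a curve over $\Q$ are all rational if the
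Chabauty--Kim method is sharp at a set of primes of density one. Betts and
Stix \cite{BS} proved, over fields without CM subfields, that such sections
give finitely many points at each finite place. We know of no example in
the literature where the conjecture has been verified over a number field
for a curve with a rational point and a simple Jacobian of rank greater
than the genus.

The map in (B) need not be surjective, by Hoshi's examples of nongeometric
pro-$\ell$ sections \cite{Hoshi}. Its injectivity rests on a statement over
finite fields. In the full fundamental group, Frobenius classes of distinct
points are separated by the Jacobian \cite{Tamagawa}. Sa\"idi and Tamagawa
\cite{ST} studied this separation in pro-$\Sigma$ quotients, and their
anabelian theorem requires the set of primes $\Sigma$ to be large. We prove
separation for $\Sigma=\{\ell\}$, over a prime field over which the
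$\ell^2$-torsion of the Jacobian is rational.

The idea is as follows. Suppose that two points have the same pro-$\ell$
Frobenius class. The trace formula on a configuration space then produces a
permutation of all the points over a large extension field, which carries
the first point to the second and preserves $\ell$-power residue symbols.
This step is modelled on Tamagawa's use of the trace formula
\cite{Tamagawa} and Mochizuki's use of configuration spaces
\cite{Mochizuki}. On the affine line, permutations preserving power residue
symbols were classified by Carlitz \cite{Carlitz} and McConnel
\cite{McConnel}. We prove the analogue that we need in higher genus, by a
polynomial method applied to a correspondence made of graphs of Frobenius.
A theorem of Porowski \cite{Porowski} then gives (B).

For (A) we take $\ell=2$. We arrange that the relevant global pro-$2$
Galois group equals one of its decomposition groups. Such groups are said
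to be of local type \cite{Wingberg}, and they also underlie Hoshi's
examples. By (B), a section is then rational as soon as one of its local
points is. We locate that point by a form of the Selmer group Chabauty
method of Poonen and Stoll \cite{PS,StollChabauty}, carried to second order
so that any number of marked points can lie in one disc. The fields are
built by primitive ramification, in the manner of \cite{GJ,Movahhedi}. The
ramified primes are controlled by Kai's theorem on prime values of linear
forms \cite{Kai}, which was brought into descent by Koymans and Pagano
\cite{KP}; see also \cite{KM}.

We do not prove the section conjecture for all curves over number fields,
and the construction does not give a dense subset of $\cM_{g,n}$ for
$g\geq3$. For a general curve over $\Q$, Corollary~\ref{cor:kim} gives a
sufficient condition that involves a single prime.

Section~\ref{sec:conventions} recalls the local points of a section.
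Section~\ref{sec:frobenius} proves separation over prime fields, and
Section~\ref{sec:comparison} deduces the comparison results over number
fields. Section~\ref{sec:chabauty} gives the $2$-adic criterion.
Sections~\ref{sec:generic} and~\ref{sec:towers} construct pointed curves
that satisfy it, and Section~\ref{sec:proofs} completes the proofs.

\section{Section classes and their local points}\label{sec:conventions}

This section sets up notation and states two results on sections that we
take from elsewhere. A \emph{curve} is smooth, proper, geometrically
connected and of genus at least two.

\subsection{Geometrically pro-\texorpdfstring{$\ell$}{l} groups}

For a geometrically connected variety $W$ over a field of characteristic
different from $\ell$, write $\overline W$ for its base change to an
algebraic closure, and put
\[
 E_\ell(W)=\pi_1(W)\big/\ker\bigl(\pi_1(\overline W)\to
 \pi_1(\overline W)^{(\ell)}\bigr).
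\]
A rational point $P$ gives a class of sections $s_P$. Over a finite field
it gives a conjugacy class of Frobenius elements in $E_\ell(W)$. Two such
elements that are conjugate in $E_\ell(W)$ are conjugate under the
geometric subgroup, because each of them generates the Galois quotient
topologically.

For a curve $X$ over a number field $K$, the map $X(K)\to\Sec_K(\Delta)$ is
injective by the Mordell--Weil theorem.

\subsection{Localization and reduction}

\begin{theorem}[{OpenAI \cite[Thm.~1.1]{OpenAI}}]\label{thm:local}
For a curve over a finite extension of $\Q_p$, every class of sections of
the full arithmetic fundamental group comes from a unique rational point.
\end{theorem}

Let $X$ be a curve over a number field $K$. For a finite place $w$, write
$G_w\subset G_K$ for a decomposition group and $k(w)$ for the residue
field. By the theorem, each $s\in\Sec_K(\Delta)$ has a \emph{local point}
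$x_w(s)\in X(K_w)$.

Suppose that $w\nmid\ell$ and that $X$ has good reduction $X_w$ at $w$.
Specialization \cite[Exp.~X]{SGA1} gives
\begin{equation}\label{eq:specialization}
 E_\ell(X_{K_w})\cong E_\ell(X_w)\times_{G_{k(w)}}G_w,
\end{equation}
and the section of a $K_w$-point is the pullback of the section of its
reduction. Hence the pro-$\ell$ quotients of all sections of $\pi_1(X)$
agree on the inertia group at $w$, and their values there centralize $N$.

\begin{theorem}[{Porowski \cite[Thm.~1.5]{Porowski}}]\label{thm:porowski}
Suppose that $X$ has stable reduction over $K$. Let $s$ and $t$ be sections
that come from points at all finite places. If $x_w(s)$ and $x_w(t)$ have
the same reduction for all $w$ in a set of density one, then $s=t$ in
$\Sec_K(\Delta)$.
\end{theorem}

\section{Pro-\texorpdfstring{$\ell$}{l} Frobenius classes over a prime
field}\label{sec:frobenius}

In this section $X$ is a curve of genus $g$ over $\F_p$, with Jacobian $J$,
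and $\ell\neq p$. We write $F$ for the Frobenius endomorphisms of $X$ and
$J$, and for their base changes to $\bar\F_p$.

\begin{theorem}\label{thm:separation}
Assume that $J[\ell^2]\subset J(\F_p)$. If $x,y\in X(\F_p)$ have the same
Frobenius class in $E_\ell(X)$, then $x=y$.
\end{theorem}

We keep these hypotheses on $X$, $x$ and $y$ until the end of the section.

\subsection{A permutation preserving residue symbols}

We first match every point of $X$ over a finite extension with a partner,
in such a way that $x$ is matched with $y$.

\begin{lemma}\label{lem:permutation}
Let $Q$ be a power of $p$ and put $\Omega=X(\F_Q)$. There is a permutation
$\beta$ of $\Omega$ that commutes with $F$, sends $x$ to $y$, and has the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $a\in\Omega$, the class of $\beta a-a$ in $J(\F_Q)$ has order
prime to $\ell$.
\item Let $f,f'\in\F_Q(X)^\times$, with $\dv f$ supported on $\Omega$ and
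$\dv f'=\beta(\dv f)$. If $z,z'\in\Omega$ lie outside the support of
$\dv f$, then $f(z)/f(z')$ and $f'(\beta z)/f'(\beta z')$ have the same
image in $\F_Q^\times\otimes\Z_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset X$ be the reduced finite subscheme whose set of geometric
points is $\Omega$. Let $W\subset\Res_{Z/\F_p}(X\times Z)$ be the open
subscheme parametrizing embeddings of $Z$ in $X$. Geometrically, $W$ is the
complement of the diagonals in $X^\Omega$. An $\F_p$-point of $W$ is an
injection $\Omega\to X(\bar\F_p)$ commuting with $F$. Its image is fixed by
the $Q$-power Frobenius, so it is a permutation of $\Omega$. Let
$\pi:W\to X$ be evaluation at $x$.

Call an $\ell$-power torsion sheaf on $\overline X$ \emph{unipotent} if it
is locally constant and constructible and its monodromy group is an
$\ell$-group. This class is closed under kernels, cokernels and extensions.
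On $\overline X{}^\Omega$, the extension by zero of the constant sheaf
$\F_\ell$ from $\overline W$ has a finite resolution by sums of constant
sheaves on intersections of diagonals. Each intersection is a power of
$\overline X$, on which $\pi$ is a projection. Hence the sheaves
$R^i\pi_!\F_\ell$ are unipotent.

Let $\cL$ be the lisse sheaf given by a lattice in a representation of a
finite quotient of $E_\ell(W)$ over a finite extension of $\Q_\ell$. On
$\overline W$, the sheaf $\cL/\ell^m$ is a successive extension of copies of
$\F_\ell$. So $R^i\pi_!(\cL/\ell^m)$ is unipotent, and is therefore given by
a representation of $E_\ell(X)$. Its stalks at $x$ and $y$ are isomorphic
Frobenius modules, compatibly in $m$. By the trace formula, the character of
$\cL$ has the same sum over the Frobenius classes of $\pi^{-1}(x)(\F_p)$ as
over those of $\pi^{-1}(y)(\F_p)$.

Characters span the class functions. Thus these two finite sets give the
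same multiset of conjugacy classes in every finite quotient of $E_\ell(W)$.
The identity permutation lies in the first set. It follows that some $\beta$
in the second set has the same Frobenius class as the identity in
$E_\ell(W)$. Equivalently, there is a Frobenius-invariant geometric
pro-$\ell$ path between these two points of $W$.

Over $\F_Q$, evaluation at $a$ maps this path to an invariant path from $a$
to $\beta a$. So $\beta a-a$ vanishes in
$H^1(\F_Q,T_\ell J)=J(\F_Q)\otimes\Z_\ell$, which is (i).

For (ii), assume $z\neq z'$ and put $\Omega'=\Omega\setminus\{z,z'\}$.
There is a lisse sheaf on $W_{\F_Q}$ whose stalk at an embedding $b$ is the
relative cohomology group
\[
 H^1\bigl(\overline X\setminus b(\Omega'),\{b(z),b(z')\};\Z_\ell(1)\bigr).
\]
It has a filtration with geometrically constant quotients $\Z_\ell(1)$,
$T_\ell J$, and the degree-zero part of $\Z_\ell^{\Omega'}$. Its geometric
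monodromy is therefore pro-$\ell$. The path gives a Frobenius-equivariant
isomorphism between the stalks at the identity and at $\beta$, inducing the
identity on these three quotients.

Since $T_\ell J$ has no Frobenius invariants, the Kummer class of $f$ is the
only invariant class in $H^1(\overline X\setminus\Omega',\Z_\ell(1))$ with
residue $\dv f$. The obstruction to lifting it to an invariant relative
class lies in $H^1(\F_Q,\Z_\ell(1))=\F_Q^\times\otimes\Z_\ell$ and equals
$f(z)/f(z')$, up to a universal sign. The same description applies to $f'$
in the stalk at $\beta$. This proves (ii).
\end{proof}

\subsection{A correspondence of valence zero}

Property (ii) applies only to principal divisors whose image under $\beta$
is also principal. Graphs of Frobenius provide a family of them.

The characteristic polynomial of $F$ on $J$ has no real root. Otherwise both
$\sqrt p$ and $-\sqrt p$ would be roots. As $(F-1)/\ell^2$ is an
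endomorphism, the two numbers $(\pm\sqrt p-1)/\ell^2$ would be algebraic
integers, but their sum is $-2/\ell^2$. By P\'olya's theorem on positive
polynomials, multiplying the characteristic polynomial by a large power of
$1+T$ gives a monic polynomial
\[
 \Phi(T)=\sum_{i=0}^dc_iT^i,\qquad c_i\in\Z_{>0},\qquad
 \Phi(F)=0\text{ on }J.
\]
Let $\Gamma_i=\{(a,F^ia)\}\subset X\times X$. The divisors
$\Phi(F)a=\sum c_iF^ia$ are linearly equivalent for all $a$. By the seesaw
principle, $\sum c_i\Gamma_i$ is the zero divisor of a section
\[
 G\in H^0(X\times X,\cA\boxtimes\cB)=H^0(X,\cA)\otimes H^0(X,\cB),
\]
where $\cA$ and $\cB$ are line bundles over $\F_p$ of degrees $\Phi(p)$ and
$\Phi(1)$. For $z\in X(\F_p)$ we have
\begin{equation}\label{eq:rational-column}
 \dv G(\,\cdot\,,z)=\Phi(p)\,z.
\end{equation}
The expression
\[
 R(a,a';z,z')=\frac{G(a,z)G(a',z')}{G(a,z')G(a',z)}
\]
is a rational function on $X^4$ defined over $\F_p$.

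For a large integer $\nu$ put
\[
 Q=p^{\ell^\nu},\qquad e=(Q-1)/\ell^\nu.
\]
Since $F\equiv1\pmod{\ell^2}$ on $T_\ell J$, the group $J[\ell^\nu]$ is
rational over $\F_Q$. By the Weil pairing $e$ is an integer, and it is prime
to $p$. Choose $\beta$ as in Lemma~\ref{lem:permutation}. From now on,
\emph{almost all} $a\in\Omega$ means all but a number that is bounded
independently of $\nu$. Note that $|\Omega|\sim Q$ and $e=o(Q)$ as
$\nu\to\infty$.

Choose bases of the fibers of $\cA$ and $\cB$ at the points of $\Omega$. The
function $G(a,\cdot)/G(a',\cdot)$ has divisor $\Phi(F)(a-a')$, and $\beta$
commutes with $F$. So Lemma~\ref{lem:permutation}(ii) gives
\begin{equation}\label{eq:cross-ratio}
 R(\beta a,\beta a';\beta z,\beta z')^e=R(a,a';z,z')^e
\end{equation}
for all $a,a',z,z'\in\Omega$ at which the four values of $G$ are nonzero.

The matrices $G(\beta a,\beta z)^e$ and $G(a,z)^e$ have their zeros in the
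same positions, with at most $d+1$ in each row and column. By
\eqref{eq:cross-ratio}, any two rows of their entrywise quotient are
proportional where both are defined. Any three rows have a common column in
which all are defined. Hence there are functions
$\xi,\eta:\Omega\to\F_Q^\times$ such that
\begin{equation}\label{eq:monomial}
 G(\beta a,\beta z)^e=\xi(a)\eta(z)\,G(a,z)^e\qquad(a,z\in\Omega).
\end{equation}

\subsection{Rigidity of the permutation}

The sections in \eqref{eq:monomial} have large degree, but their logarithmic
derivatives do not. For $w\in X(\bar\F_p)$, choose a local parameter and a
local trivialization of $\cB$ at $w$. Let $\partial$ be the resulting
derivative in the second variable, and put
\[
 \phi_w=\frac{\partial G(\,\cdot\,,w)}{G(\,\cdot\,,w)}\in\bar\F_p(X).
\]
These functions do not depend on $\nu$.

\begin{lemma}\label{lem:generate}
There are $w_1,\ldots,w_m$ and $r\geq0$ such that
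$\phi_{w_1},\ldots,\phi_{w_m}$ generate the subfield $(F^r)^*\bar\F_p(X)$
over $\bar\F_p$.
\end{lemma}

\begin{proof}
Suppose that $w$ has degree greater than $d$ over $\F_p$. The points
$F^{-i}w$, for $0\leq i\leq d$, are then distinct. The poles of $\phi_w$ are
the points $F^{-i}w$ with $p\nmid c_i$, and the pole at $F^{-i}w$ has order
$p^i$. As $c_d=1$, there is exactly one pole of maximal order, namely
$F^{-d}w$.

The field generated by all the $\phi_w$ is generated by finitely many of
them, and it defines a finite map from $\overline X$. Almost every fiber of
this map has as many points as the separable degree, all with the same
ramification index. By the previous paragraph the separable degree is one.
So the map is a power of Frobenius, up to an isomorphism of the target.
\end{proof}

\begin{proposition}[Rigidity]\label{prop:rigidity}
If $\nu$ is large, there is $j\in\Z$ such that $p^j\equiv1\pmod{\ell^\nu}$
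and $\beta a=F^ja$ for almost all $a\in\Omega$.
\end{proposition}

\begin{proof}
Let $V\subset H^0(\overline X,\cA^e)$ be the span of the sections
$G(\cdot,z)^e$ with $z\in\Omega$. By \eqref{eq:monomial}, for every $f\in V$
there is $f^\beta\in V$ such that
\[
 f(\beta a)=\xi(a)f^\beta(a)\qquad(a\in\Omega).
\]
For large $\nu$ we have $e\Phi(1)<|\Omega|$. The evaluations at points of
$\Omega$ then span the dual of $H^0(\overline X,\cB^e)$. So $V$ contains the
contraction of $G^e$ with every linear functional in the second variable. In
particular it contains $G(\cdot,w)^e$ and
\[
 \partial(G^e)(\cdot,w)=e\,\phi_w\,G(\cdot,w)^e.
\]
As $p\nmid e$, the function $\phi_w$ is a ratio $f_1/f_2$ of elements of $V$,
where $f_2$ has at most $d+1$ distinct zeros. Put
$\psi_w=f_1^\beta/f_2^\beta$. This rational function has degree at most
$e\Phi(p)$, and
\[
 \psi_w(a)=\phi_w(\beta a)\quad\text{for almost all }a\in\Omega.
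\]

Let $\phi=(\phi_{w_i})_i$ and $\psi=(\psi_{w_i})_i$, with the $w_i$ of
Lemma~\ref{lem:generate}. Write $\phi=\phi^0\circ F^r$, where $\phi^0$ is a
birational map from $\overline X$ to a closed curve $C\subset\bA^m$. Fix
finitely many equations for $C$. If $H$ is one of them, $H(\psi)$ has degree
$O(e)$ and vanishes at almost all points of $\Omega$. For large $\nu$ it is
therefore zero, so $\psi$ maps to $C$. The map $\psi$ is not constant,
because $\phi\circ\beta$ has fibers of bounded size. Thus
$\Psi=(\phi^0)^{-1}\circ\psi$ is a nonconstant endomorphism of
$\overline X$, and
\[
 \Psi(a)=F^r\beta a\qquad(a\in\Omega_0),
\]
where $\Omega_0$ contains almost all points of $\Omega$. Since $g\geq2$, the
Riemann--Hurwitz formula shows that $\Psi=\sigma F^{r'}$ for an automorphism
$\sigma$ of $\overline X$ and some $r'\geq0$.

The differences of points of $\Omega_0$ generate $J(\F_Q)$. Otherwise a
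nontrivial character $\chi$ of $J(\F_Q)$ would be constant on $\Omega_0-x$,
contradicting Weil's bound
$|\sum_{a\in\Omega}\chi(a-x)|\leq(2g-2)\sqrt Q$. For $a,a'\in\Omega_0$, the
element
\[
 (\sigma_*F^{r'}-F^r)(a-a')=F^r\bigl((\beta a-a)-(\beta a'-a')\bigr)
\]
has order prime to $\ell$, by Lemma~\ref{lem:permutation}(i). Hence
$\sigma_*F^{r'}=F^r$ on $J[\ell^\nu]$. In particular $\sigma$ acts trivially
on $J[\ell^2]$. As $\ell^2\geq3$, Serre's rigidity lemma gives $\sigma=1$.

Put $j=r'-r$. Then $\beta=F^j$ on $\Omega_0$, and $F^j$ acts trivially on
$J[\ell^\nu]$. The Weil pairing gives $p^j\equiv1\pmod{\ell^\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $\nu$ be large, and let $\Omega_0$ be the set on which $\beta=F^j$. Fix
$a',z'\in\Omega_0$ with $a'\neq x,y$ and $G(a',z')\neq0$. The point
$y=\beta x$ is fixed by $F$, and $R$ is defined over $\F_p$. So for almost
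all $a$, equation \eqref{eq:cross-ratio} gives
\[
 R(a,a';x,z')^e=R(F^ja,F^ja';y,F^jz')^e
 =\bigl(R(a,a';y,z')^e\bigr)^{p^j}=R(a,a';y,z')^e.
\]
The last equality holds because a nonzero $e$th power in $\F_Q$ is an
$\ell^\nu$th root of unity. Thus $G(a,x)^e=c\,G(a,y)^e$ for almost all
$a\in\Omega$, with a constant $c\neq0$. Both sides are sections of $\cA^e$,
which has degree $o(Q)$, so they are equal. By \eqref{eq:rational-column}
their divisors are $e\Phi(p)x$ and $e\Phi(p)y$. Hence $x=y$.
\end{proof}

\begin{remark}
The base field cannot be replaced by an arbitrary finite field. Under our
hypothesis, $E_\ell(X)$ is the product of a pro-$\ell$ group and the central
factor $\prod_{\ell'\neq\ell}\Z_{\ell'}$. So if $\ell\nmid m$, a point
$a\in X(\F_{p^m})$ and its conjugate $Fa$ have the same Frobenius class in
$E_\ell(X_{\F_{p^m}})$.
\end{remark}

\section{Comparison of sections over number fields}\label{sec:comparison}

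Let $X$ be a curve over a number field $K$, and let $\ell$ be any prime. We
pass first from pro-$\ell$ conjugacy to profinite conjugacy, and then from a
single local point to pro-$\ell$ conjugacy.

\subsection{From one prime to all primes}

\begin{theorem}\label{thm:comparison}
The map $\Sec_K(\Delta)\to\Sec_K(N)$ is injective.
\end{theorem}

\begin{proof}
Let $s$ and $t$ have the same image. Choose a finite Galois extension $L/K$
over which $X$ has stable reduction and $J[\ell^2]$ is rational. Let
$w\nmid\ell$ be a place of $L$ of good reduction whose residue field is a
prime field. By \eqref{eq:specialization}, the reductions of $x_w(s)$ and
$x_w(t)$ have the same Frobenius class in $E_\ell(X_w)$. They are equal by
Theorem~\ref{thm:separation}. These places have density one. By
Theorem~\ref{thm:porowski}, we may conjugate $s$ so that $s=t$ on $G_L$.

For $\gamma\in G_K$, the element $z=s(\gamma)t(\gamma)^{-1}\in\Delta$
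centralizes $t(G_L)$, because $G_L$ is normal. Let $\Delta_0\subset\Delta$
be open and characteristic, and let $\Delta_1$ be generated by $\Delta_0$
and $z$. Then $t(G_L)$ normalizes $\Delta_1$, and $\Delta_1^{\mathrm{ab}}$
is the Tate module of the Jacobian of a curve over $L$. This module has no
nonzero $G_L$-invariants, so $z$ maps to zero in it. Since
$\Delta_1/\Delta_0$ is cyclic, $z\in\Delta_0$. As $\Delta_0$ was arbitrary,
$z=1$.
\end{proof}

\subsection{From one place to one prime}

Let $S$ be a finite set of finite places that contains the places above
$\ell$ and those of bad reduction. Let $G_S$ be the Galois group of the
maximal extension of $K$ unramified at the finite places outside $S$, and
let $G_S(\ell)$ be its maximal pro-$\ell$ quotient. Write $L^\bullet N$ for
the closed lower central series, and put
$V_r=\Gr^r_LN\otimes_{\Z_\ell}\Q_\ell$.

\begin{proposition}[Sections rational at one place]\label{prop:one-place}
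Let $v\in S$. Assume one of the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $J[\ell]\subset J(K)$, and $G_v\to G_S(\ell)$ is surjective.
\item $X$ has good reduction at $v$, and $H^1(G_S,V_r)\to H^1(G_v,V_r)$ is
injective for every $r\geq1$.
\end{enumerate}
If $s\in\Sec_K(\Delta)$ and $x_v(s)=P\in X(K)$, then $s=s_P$.
\end{proposition}

\begin{proof}
Choose representatives that agree on $G_v$. Let $\alpha:G_K\to\Aut(N)$ be
conjugation by $s_P$, and let $z(\gamma)\in N$ be the image of
$s(\gamma)s_P(\gamma)^{-1}$. Then
\[
 (z,\alpha):G_K\longrightarrow N\rtimes\Aut(N)
\]
is a homomorphism. It factors through $G_S$ by \eqref{eq:specialization},
and $z=1$ on $G_v$. By Theorem~\ref{thm:comparison}, it suffices to prove
that $z=1$.

In case (i), $\alpha$ acts trivially on the Frattini quotient $J[\ell]$ of
$N$, so its image is pro-$\ell$. Then $(z,\alpha)$ factors through
$G_S(\ell)$, and $z=1$ by surjectivity.

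In case (ii), suppose that $z$ takes values in $L^rN$. Its image in $V_r$ is
a cocycle vanishing on $G_v$. By hypothesis it is the coboundary of a
vector, which must be fixed by $G_v$. The representation $V_r$ is a quotient
of $(V_\ell J)^{\otimes r}$. At $v$ it is unramified or crystalline, and pure
of weight $-r$, so it has no nonzero invariants. Thus the cocycle is zero.
The module $\Gr_L^rN$ is torsion-free, by \cite{Labute} and
\cite[Prop.~4.1]{LW}. So $z$ takes values in $L^{r+1}N$, and induction gives
$z=1$.
\end{proof}

\section{A \texorpdfstring{$2$}{2}-adic Chabauty criterion}\label{sec:chabauty}

We now take $\ell=2$. For certain hyperelliptic curves we reduce the section
conjecture to a condition on an additive subgroup of a finite field.

\subsection{Square classes and admissible pairs}

Let $K$ be a totally imaginary number field in which $2$ is inert. Write $v$
for the place above $2$, and $\cO$ and $k$ for the valuation ring and the
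residue field of $K_v$. A bar denotes reduction modulo $2$, and $[\,\cdot\,]$
the Teichm\"uller lift. Define a homomorphism
\[
 \lambda:K_v^\times/K_v^{\times2}\longrightarrow k,\qquad
 \lambda\bigl(2^m[a](1+2t)\bigr)=\bar t.
\]
Its kernel is $\langle2,\varepsilon\rangle$, where $\varepsilon$ is a unit
such that $K_v(\sqrt\varepsilon)$ is the unramified quadratic extension. In
unramified extensions, $\lambda$ is compatible with inclusions and carries
norms to traces. The Hilbert symbol on $\cO^\times/\cO^{\times2}$ has radical
$\langle\varepsilon\rangle$. It therefore induces a nondegenerate
$\F_2$-bilinear pairing $\langle\,,\rangle$ on $k$. For an unramified
extension with residue field $k'$, the projection formula gives
\begin{equation}\label{eq:projection}
 \langle a,t\rangle_{k'}=\langle a,\Tr_{k'/k}t\rangle_k
 \qquad(a\in k,\ t\in k').
\end{equation}

For a finite set $S\ni v$ of finite places, let
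$U_S\subset K^\times/K^{\times2}$ be the group of classes with even
valuation outside $S$, and put
\[
 A(K,S)=\lambda(U_S)\subset k.
\]
We call $(K,S)$ \emph{admissible} if the kernel of $\lambda$ on $U_S$ is
$\langle2\rangle$. In that case $U_S$ injects into
$K_v^\times/K_v^{\times2}$. By Kummer theory and the Frattini argument,
$G_v\to G_S(2)$ is then surjective.

\subsection{Discs, logarithms and Kummer classes}

Put $I=\{0,\ldots,2g+1\}$. Let $a_i\in\cO_K$, for $i\in I$, have distinct
reductions $\alpha_i\in k$. Let $X$ be the curve
\begin{equation}\label{eq:curve}
 2y^2=f(x)=\prod_{i\in I}(x-a_i),
\end{equation}
with Weierstrass points $W_i=(a_i,0)$. Put
\[
 d_j=\prod_{i\neq j}(\alpha_j+\alpha_i),\qquad
 \mu_{ji}=\frac1{\alpha_j+\alpha_i}\quad(i\neq j),\qquad
 \mu_{jj}=\sum_{i\neq j}\mu_{ji}.
\]
For each $j$ fix an index $j^*\neq j$, with $0^*=1$, and define
\[
 \mm_j=(\mu_{ji}+\mu_{jj^*})_{i\neq j,j^*}\in k^{2g}.
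\]
All coordinates of $\mm_j$ are nonzero.

The points at infinity are not defined over $K_v$. If $x\in K_v$ is not
congruent to any $a_j$ modulo $2$, then $f(x)$ has even valuation. By
Hensel's lemma, $X(K_v)$ is therefore the disjoint union of the $2g+2$ discs
\[
 D_j(y)=\bigl(\xi_j(2y^2),y\bigr),\qquad y\in\cO,
\]
where $\xi_j(T)=a_j+T/f'(a_j)+\cdots\in\cO[[T]]$ solves $f(\xi_j)=T$.

Use the differentials $x^r\,dy/f'(x)$, for $0\leq r<g$, to define the
logarithm $J(K_v)\to K_v^g$. Termwise integration introduces only odd
denominators, and gives
\begin{equation}\label{eq:log}
 L_j(y):=\log\bigl(D_j(y)-W_j\bigr)
 =y\vv_j+2y^3\ww_j+\sum_{m\geq2}2^my^{2m+1}\ww_{j,m},
\end{equation}
with all the vectors in $\cO^g$. As $f''\equiv0\pmod2$, we have
\[
 \bar\vv_j=d_j^{-1}(\alpha_j^r)_{0\leq r<g},\qquad
 \bar\ww_j=d_j^{-2}(r\alpha_j^{r-1})_{0\leq r<g}.
\]
So $\bar\vv_0,\ldots,\bar\vv_{g-1}$ is a basis of $k^g$, and $\bar\vv_0$ and
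$\bar\ww_0$ are linearly independent.

\begin{lemma}\label{lem:exp}
There is a continuous homomorphism $\Exp:\cO^g\to J(K_v)$ such that
$\Exp L_j(y)=D_j(y)-W_j$ for all $j\in I$ and $y\in\cO$.
\end{lemma}

\begin{proof}
The maps $D_j$ and $L_j$ are rigid analytic on the closed unit disc. The map
$(y_j)_{j<g}\mapsto\sum_{j<g}L_j(y_j)$ is congruent modulo $2$ to a linear
isomorphism, so it is an automorphism of the closed unit polydisc. Compose
its inverse with $(y_j)\mapsto\sum_{j<g}(D_j(y_j)-W_j)$. This gives an
analytic map $\Exp$ from the polydisc to $J$ that agrees with the
exponential near the origin. Additivity and the stated identities hold near
the origin, hence everywhere by the identity principle.
\end{proof}

Let $\delta_{ii'}:J(K_v)\to K_v^\times/K_v^{\times2}$ be the Kummer map
paired with $W_i-W_{i'}\in J[2]$. On divisors it is evaluation of
$(x-a_i)/(x-a_{i'})$. The homomorphism
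$\lambda\circ\delta_{ii'}\circ\Exp$ factors through an additive map
$\kappa_{ii'}:k^g\to k$. Put
\[
 \kappa_j=(\kappa_{ij^*})_{i\neq j,j^*}:k^g\longrightarrow k^{2g}.
\]

\begin{lemma}\label{lem:kummer}
For $t\in k$,
\[
 \kappa_j(t\bar\vv_j)=t^2d_j^{-1}\mm_j,\qquad
 \kappa_0(t\bar\ww_0)=t^2\mm'.
\]
Here $\mm'$ is given by regular functions over $\F_2$, depending only on
$g$, on the space of tuples of distinct $\alpha_i$. It is nowhere a multiple
of $\mm_0$.
\end{lemma}

\begin{proof}
At $D_j(y)$ we have $x\equiv a_j+2y^2/f'(a_j)\pmod4$. So for $i\neq j$,
\[
 \lambda\Bigl(\frac{x-a_i}{a_j-a_i}\Bigr)=\bar y^2d_j^{-1}\mu_{ji}.
\]
On $X$, the function $x-a_j$ agrees with $\prod_{i\neq j}(x-a_i)$ up to a
constant and a square. Hence, for all $i,i',j$,
\begin{equation}\label{eq:kappa}
 \kappa_{ii'}(t\bar\vv_j)=t^2d_j^{-1}(\mu_{ji}+\mu_{ji'}).
\end{equation}
This gives the first formula. Expanding $\bar\ww_0$ in the basis
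$(\bar\vv_j)_{j<g}$ gives the second.

It remains to show that $\kappa_0$ is injective. If it kills
$\sum_{j<g}t_j\bar\vv_j$, then by \eqref{eq:kappa} the rational function
$\sum_{j<g}t_j^2d_j^{-1}/(\alpha_j+T)$ takes the same value at the $g+2$
points $\alpha_g,\ldots,\alpha_{2g+1}$. Its degree is at most $g$, so it is
constant and all $t_j$ vanish.
\end{proof}

\subsection{The criterion}

Given $u_1,\ldots,u_n\in k$, put $h_l=u_l^2/d_0$. Let $H_0$ be the
$\F_2$-span of the $h_l$, and let $Z_0$ be the $\F_2$-span of the monomials
of degree three in the $u_l$. For $j\neq0$ put $H_j=Z_j=0$. We say that an
additive subgroup $A\subset k$ is \emph{transverse} if, for all $j\in I$,
$h\in k$ and $z\in Z_j$,
\begin{equation}\label{eq:transverse}
 h\mm_j+z^2\mm'\in A^{2g}
 \quad\Longrightarrow\quad z=0\text{ and }h\in H_j.
\end{equation}

\begin{proposition}\label{prop:criterion}
Let $(K,S)$ be admissible, and suppose that the differences $a_i-a_{i'}$ in
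\eqref{eq:curve} are $S$-units. Let $P_l=D_0(y_l)\in X(K)$ for
$1\leq l\leq n$, and put $u_l=\bar y_l$. Assume that the monomials of degree
three in the $u_l$ are linearly independent over $\F_2$, and that $A(K,S)$
is transverse. Then every class in $\Sec_K(\Delta)$ comes from one of the
points $W_j$, $P_l$, $\iota P_l$.
\end{proposition}

\begin{proof}
The curve has good reduction outside $S$, and $J[2]\subset J(K)$. Let
$\Lambda\subset\cO^g$ be the $\Z_2$-module of vectors $\uu$ such that the
Kummer class of $\Exp\uu$ in $H^1(G_v,T_2J)$ is the restriction of a class in
$H^1(G_S,T_2J)$. Pairing with $J[2]$ shows that
\begin{equation}\label{eq:lambda-in-A}
 \kappa_j(\bar\uu)\in A(K,S)^{2g}\qquad(\uu\in\Lambda,\ j\in I).
\end{equation}

We claim that $\Lambda$ is saturated in $\cO^g$. Suppose that
$2\uu\in\Lambda$, and let $\zeta$ be a corresponding global class. The map
$H^1(G_S,J[2])\to H^1(G_v,J[2])$ is injective by admissibility, so
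$\zeta=2\zeta'$ for a global class $\zeta'$. The restriction of $\zeta'$
differs from the class of $\Exp\uu$ by a $2$-torsion class. Such a class
comes from $J[2]$, and so is global. Hence $\uu\in\Lambda$.

Let $s$ be a section, and write $x_v(s)=D_j(y)$. The difference of $s$ and
$s_{W_j}$ defines a class in $H^1(G_S,T_2J)$, by \eqref{eq:specialization}.
So $L_j(y)\in\Lambda$. In the same way $L_0(y_l)\in\Lambda$ for every $l$.

Suppose first that $j\neq0$ and $y\neq0$. Let $e$ be the valuation of $y$.
By \eqref{eq:log}, the vector $2^{-e}L_j(y)\in\Lambda$ reduces to a nonzero
multiple of $\bar\vv_j$. Together with \eqref{eq:lambda-in-A} and
Lemma~\ref{lem:kummer}, this contradicts transversality. So $x_v(s)=W_j$
when $j\neq0$.

Now let $j=0$. The $u_l$ are linearly independent over $\F_2$, so
$\sum\Z_2y_l$ is a direct summand of $\cO$. Write
\[
 y=\sum_lc_ly_l+y',\qquad c_l\in\Z_2,
\]
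with $y'$ in a fixed complement. Let $\mathfrak c\subset\Z_2$ be the ideal
generated by the elements $c_l^3-c_l$ and $c_lc_{l'}$ for $l\neq l'$. For
odd $m$, we have
\[
 y^m-\sum_lc_ly_l^m\in y'\cO+\mathfrak c\cO.
\]
For $m=3$ this expression is congruent modulo $y'\cO$ to
\[
 C=\Bigl(\sum_lc_ly_l\Bigr)^3-\sum_lc_ly_l^3.
\]
As a cubic form in the $y_l$, the element $C$ has coefficients
$c_l^3-c_l$, $3c_l^2c_{l'}$ and $6c_lc_{l'}c_{l''}$. They generate
$\mathfrak c$, because
$c_lc_{l'}=c_l(c_l^2c_{l'})-(c_l^3-c_l)c_{l'}$.

Suppose that the ideal $y'\cO+2\mathfrak c\cO$ is nonzero, and write it as
$2^e\cO$. By \eqref{eq:log},
\[
 L_0(y)-\sum_lc_lL_0(y_l)\equiv y'\vv_0+2C\ww_0\pmod{2^{e+1}}.
\]
By saturation, $\Lambda$ contains a vector that reduces to
$t\bar\vv_0+z\bar\ww_0$, where
\[
 t=\overline{2^{-e}y'},\qquad z=\overline{2^{1-e}C}\in Z_0.
\]
If $y'$ has valuation $e$, then $t$ is not in the span of the $u_l$, so
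$t^2/d_0\notin H_0$. Otherwise $2\mathfrak c=2^e\Z_2$, and $z\neq0$ by the
independence of the cubic monomials. In both cases \eqref{eq:lambda-in-A}
and Lemma~\ref{lem:kummer} contradict transversality.

Therefore $y'=0$ and $\mathfrak c=0$, which means that $y=0$ or $y=\pm y_l$
for some $l$. In every case $x_v(s)$ is one of the listed rational points.
Proposition~\ref{prop:one-place}(i) completes the proof.
\end{proof}

\section{Generic residual parameters}\label{sec:generic}

The group $A(K,S)$ has about half the dimension of $k$, and it grows as the
curve and its points are constructed. Here we choose the reductions of all
the data in advance, so that the enlarged group is transverse.

\subsection{Parameters and generators}

Fix $g\geq2$ and $n\geq1$. Let $\Theta$ be the open subset of affine space
over $\F_2$ with coordinates
\[
 \sigma_i,\ b_i\quad(i\in I),\qquad u_1,\ldots,u_n,\qquad
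 \tau_0,\ldots,\tau_{n+1},
\]
on which the $\sigma_i$ are distinct. Put $\alpha_i=\sigma_i^2$. Then
$\mu_{ji}$, $\mm_j$, $\mm'$ and $h_l$ are regular on $\Theta$. For $i<i'$ put
\[
 \lambda_{ii'}=(b_i+b_{i'}+\sigma_i\sigma_{i'}+\alpha_{i'})\,\mu_{ii'}.
\]
The congruence
$[\alpha_i]+[\alpha_{i'}]\equiv[\alpha_i+\alpha_{i'}]+2[\sigma_i\sigma_{i'}]
\pmod4$ shows that
\begin{equation}\label{eq:digits}
 a_i\equiv[\alpha_i]+2[b_i]\pmod4\ \text{ for all }i
 \quad\Longrightarrow\quad\lambda(a_i-a_{i'})=\lambda_{ii'}.
\end{equation}
By the \emph{generators} we mean the functions $\lambda_{ii'}$, the functions
$\tau_m$, and the coordinates of $h_1\mm_0,\ldots,h_n\mm_0$.

Let $M_i$ be the $\F_2$-span of the algebraically independent functions
$\mu_{ir}$, for $r\neq i$.

\begin{lemma}\label{lem:proportional}
Let $\rho\in\bar\F_2(\sigma_0,\ldots,\sigma_{2g+1})$ be nonzero. Then
$\rho\mm_j$ is not a constant vector. If its coordinates lie in $M_i$, then
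$i=j$ and $\rho=1$.
\end{lemma}

\begin{proof}
The coordinates of $\mm_j$ are nonproportional linear forms in the
$\mu_{jr}$. This gives the first assertion. If $i=j$, unique factorization
shows that $\rho$ is constant, hence equal to $1$.

Let $i\neq j$, and choose distinct indices $r,r',r''$ outside $\{i,j\}$. The
quotient $(\mu_{jr}+\mu_{jr'})/(\mu_{jr}+\mu_{jr''})$ would be a ratio of two
elements of $M_i$. It is a cross-ratio of
$\alpha_j,\alpha_r,\alpha_{r'},\alpha_{r''}$, so it is unchanged by
$\alpha\mapsto1/(\alpha+\alpha_i)$. It therefore equals
\[
 \frac{(\mu_{ir}+\mu_{ir'})(\mu_{ij}+\mu_{ir''})}
      {(\mu_{ir}+\mu_{ir''})(\mu_{ij}+\mu_{ir'})},
\]
which is not a ratio of linear forms.
\end{proof}

\begin{lemma}[Identities among the generators]\label{lem:identities}
Fix $j\in I$. Let $z$ be a cubic form in the $u_l$ over $\F_2$, with $z=0$
if $j\neq0$. Let
\begin{equation}\label{eq:e}
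 \ee=z^2\mm'+\sum_\gamma\gamma\,\cc_\gamma,\qquad\cc_\gamma\in\F_2^{2g},
\end{equation}
where $\gamma$ runs over the generators. If $h\in\bar\F_2(\Theta)$ and
$h\mm_j+\ee$ is constant, then $z=0$. Moreover $h=0$ if $j\neq0$, and $h$ is
an $\F_2$-linear combination of the $h_l$ if $j=0$.
\end{lemma}

\begin{proof}
The vector $\ee$, and hence $h$, is a polynomial in the variables
$b,u,\tau$ over $\bar\F_2(\sigma)$. The coefficient in $\ee$ of each
nonconstant monomial must be a multiple of $\mm_j$.

The terms of degree six in $u$ give $z=0$, by Lemma~\ref{lem:kummer}. We
apply Lemma~\ref{lem:proportional} to the others. The coefficient of
$\tau_m$ is a constant vector, so it vanishes. The coefficient of $b_i$ is
$\sum_{i'\neq i}\mu_{ii'}\cc_{ii'}$, where $\cc_{ii'}=\cc_{i'i}$ is the vector
attached to the pair $\{i,i'\}$. It vanishes for $i\neq j$. Every pair
contains an index other than $j$, so all $\cc_{ii'}$ vanish. The coefficient
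of $u_l^2$ is $d_0^{-1}$ times a vector with coordinates in $M_0$. That
vector is zero, or else $j=0$ and it equals $\mm_0$. Finally, the constant
term of $h$ times $\mm_j$ is a constant vector, so that term is zero.
\end{proof}

\subsection{Choice of a transverse specialization}

\begin{proposition}\label{prop:generic}
Let $k$ have $q$ elements, where $q$ is a power of $2$ that is sufficiently
large in terms of $g$ and $n$. Let $A_*\subset k$ be an additive subgroup of
order $q^{1/2}$. There is a point of $\Theta(k)$ at which the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The generators are linearly independent over $\F_2$ modulo $A_*$. The
monomials of degree three in the $u_l$ are linearly independent over $\F_2$.
\item The group $\widehat A$ spanned by $A_*$ and the generators is
transverse.
\item For each nonzero $h\in H_0$, the first coordinate of $h\mm_0$ pairs
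nontrivially with one of $\tau_1,\ldots,\tau_{n+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We estimate the proportion of $\Theta(k)$ at which each condition fails.
Implied constants depend only on $g$ and $n$. Put $D=\dim\Theta$.

Every nontrivial $\F_2$-combination of the generators is a nonconstant
function. So its value lies in $A_*$ with probability $O(q^{-1/2})$. A
nonzero cubic form vanishes with probability $O(q^{-1})$. Thus (G1) fails
with probability $O(q^{-1/2})$. For fixed $\sigma$ and $u$, condition (G3)
fails with probability less than $2^n\cdot2^{-(n+1)}=1/2$.

For (G2) there are $O(1)$ choices of $j$ and of $\ee$ as in \eqref{eq:e}.
Fix one, and consider the morphism
\[
 \varphi:\bA^1\times\Theta\longrightarrow\bA^{2g},\qquad
 \varphi(h,\theta)=h\mm_j(\theta)+\ee(\theta).
\]
The morphism $\mm_j$ is dominant. By semicontinuity of fiber dimension at
$\eta=0$, so is $(\eta,\theta)\mapsto(\eta,\mm_j+\eta\ee)$. Hence $\varphi$
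is dominant.

Stratify $\bA^1\times\Theta$ over $\bar\F_2$ by irreducible locally closed
subvarieties $Y$, on each of which all nonempty fibers of $\varphi$ have
dimension $\dim Y-r_Y$, where $r_Y=\dim\overline{\varphi(Y)}$. A fixed
subvariety of $\bA^{2g}$ of dimension $r$ has $O(|A_*|^r)$ points in
$A_*^{2g}$. So the number of $k$-points of $Y$ that map into $A_*^{2g}$ is
\[
 O\bigl(q^{\dim Y-r_Y/2}\bigr).
\]
For the open stratum this is $O(q^{D+1-g})=O(q^{D-1})$. For the other strata
it is $O(q^{D-1/2})$, unless $\dim Y=D$ and $\varphi$ is constant on $Y$. If
such a stratum does not dominate $\Theta$, it lies over $O(q^{D-1})$ points
of $\Theta(k)$. If it does, it is contained in the graph of a regular
function $h$ to which Lemma~\ref{lem:identities} applies. Its points then
satisfy the conclusion of \eqref{eq:transverse}.

Hence (G2) fails with probability $O(q^{-1/2})$. For large $q$ the three
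probabilities have sum less than one.
\end{proof}

\section{Towers of admissible fields}\label{sec:towers}

We now realize the chosen parameters over number fields, adding one marked
point with each quadratic extension. A \emph{prime element} is an algebraic
integer that generates a prime ideal. We use the following consequence of
the asymptotic formula in \cite{Kai}.

\begin{theorem}[Kai]\label{thm:kai}
Let $K$ be a number field. Let $\psi_1,\ldots,\psi_t\in\cO_K[T_1,\ldots,T_m]$
have degree one, with pairwise nonproportional linear parts. Suppose that
modulo each prime of $K$ there is a point at which no $\psi_i$ vanishes.
Then the points of $\cO_K^m$ at which all the $\psi_i$ are prime elements are
Zariski dense in $\bA^m_K$.
\end{theorem}

\subsection{Quadratic extensions}

\begin{lemma}[Going up]\label{lem:up}
Let $(K,S)$ be admissible and put $A=A(K,S)$. Let
$\varpi_0,\ldots,\varpi_t$ be pairwise nonassociate prime elements outside
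$S$. Suppose that their product $c$ has the square class of $\varepsilon$ at
$v$, and that $\lambda(\varpi_1),\ldots,\lambda(\varpi_t)$ are linearly
independent modulo $A$. Put $K'=K(\sqrt c)$, and let $S'$ be the set of
places above $S$. Then $(K',S')$ is admissible. The group
$A'=A(K',S')\subset k'$ satisfies
\[
 A'\cap k\subset A+\langle\lambda(\varpi_1),\ldots,\lambda(\varpi_t)\rangle,
 \qquad \Tr_{k'/k}A'\subset A.
\]
If $\varpi_i\equiv1$ modulo all odd primes in $S$, then $\Tr_{k'/k}A'$ is
orthogonal to $\lambda(\varpi_i)$.
\end{lemma}

\begin{proof}
The prime $2$ is inert in $K'$. Let $T$ be the set of primes generated by the
$\varpi_i$. These are the primes that ramify in $K'$. We have
$U_{S\cup T}=U_S\times\langle\varpi_0,\ldots,\varpi_t\rangle$, and the kernel
of $\lambda$ on this group is $\langle2,c\rangle$.

Let $b\in U_{S'}$. Its norm $\Nm b$ lies in $U_S$ and has even valuation at
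$v$. This gives $\Tr A'\subset A$. Suppose that $\lambda(b)\in k$. Then
$\lambda(\Nm b)=0$, so $\Nm b$ is a square by admissibility. The sequence
\[
 K^\times/K^{\times2}\longrightarrow K'^\times/K'^{\times2}
 \xrightarrow{\ \Nm\ }K^\times/K^{\times2}
\]
is exact, so $b$ comes from a class $b_0$ over $K$. This class lies in
$U_{S\cup T}$, which gives the bound on $A'\cap k$. If $\lambda(b)=0$, then
$b_0\in\langle2,c\rangle$ and $b\in\langle2\rangle$. So $(K',S')$ is
admissible.

Finally, every $b\in U_{S'}$ has even valuation at the ramified prime above
$\varpi_i$. So $\Nm b$ is a square at $\varpi_i$. If $\varpi_i\equiv1$ modulo
the odd primes in $S$, the Hilbert symbol $(\Nm b,\varpi_i)$ is trivial at
every place other than $v$. By reciprocity it is trivial at $v$.
\end{proof}

\begin{lemma}\label{lem:base}
There are admissible pairs $(K_0,\{v\})$ of arbitrarily large degree such
that every odd prime of $K_0$ has norm at least $2g+2$. For such a pair,
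$A(K_0,\{v\})$ has order $q^{1/2}$, where $q$ is the order of the residue
field at $v$.
\end{lemma}

\begin{proof}
For $\Q(\sqrt{-3})$ we have $U_{\{v\}}=\langle-1,2\rangle$ and
$\lambda(-1)=1$, so the pair is admissible. Given an admissible pair
$(K,\{v\})$, Dirichlet's theorem for ray classes provides a prime element
$c\equiv\varepsilon\pmod8$ that is a nonsquare modulo each odd prime of norm
less than $2g+2$. Apply Lemma~\ref{lem:up} with $t=0$. The degree doubles and
these primes remain inert. Iterating gives the first assertion.

The place $v$ is principal, so it splits in any unramified quadratic
extension. Admissibility excludes such an extension, and the class number of
$K_0$ is odd. By the unit theorem, $U_{\{v\}}$ has dimension
$[K_0:\Q]/2+1$. Its image under $\lambda$ has dimension $[K_0:\Q]/2$.
\end{proof}

\subsection{The curve and its marked points}

Fix $K_0$ as in Lemma~\ref{lem:base}, with residue field $k_0$ large enough
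for Proposition~\ref{prop:generic}. Put $A_*=A(K_0,\{v\})$, and fix a point
of $\Theta(k_0)$ satisfying (G1)--(G3).

Choose $a_i\in\cO_{K_0}$ with $a_i\equiv[\alpha_i]+2[b_i]\pmod4$, such that
all differences $a_i-a_{i'}$ are prime elements. Every odd residue field has
at least $2g+2$ elements, so Theorem~\ref{thm:kai} applies. The possible
tuples $(a_i)$ are Zariski dense. Let $X$ be the curve \eqref{eq:curve}, and
let $S_0$ consist of $v$ and these primes. By \eqref{eq:digits} and (G1), the
pair $(K_0,S_0)$ is admissible and
\[
 A_0:=A(K_0,S_0)=A_*+\langle\lambda_{ii'}\rangle.
\]
For $0\leq\nu\leq n$, let $\widehat A_\nu$ be spanned by $A_0$, all the
$\tau_m$, and the coordinates of $h_l\mm_0$ for $l\leq\nu$. Thus
$\widehat A_n=\widehat A$.

\begin{proposition}\label{prop:tower}
There are quadratic extensions $K_0\subset K_1\subset\cdots\subset K_n$ and
points $P_\nu=D_0(y_\nu)\in X(K_\nu)$ with $\bar y_\nu=u_\nu$, for
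$1\leq\nu\leq n$, with the following properties. Let $S_\nu$ be the set of
places above $S_0$, let $k_\nu$ be the residue field at $2$, and put
$A_\nu=A(K_\nu,S_\nu)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The pair $(K_\nu,S_\nu)$ is admissible, and
$\Tr_{k_\nu/k_0}A_\nu\subset A_0$.
\item $A_\nu\cap k_0\subset\widehat A_\nu$.
\item If $h\in k_\nu$, $j\in I$ and $h\mm_j\in(A_\nu+k_0)^{2g}$, then
$h\in k_0$.
\end{enumerate}
At each step there are infinitely many choices for $x(P_\nu)$.
\end{proposition}

\begin{proof}
The properties hold for $\nu=0$. Assume them for some $\nu<n$, and write
$\Tr_0=\Tr_{k_\nu/k_0}$. If $\nu\geq1$, this map kills $k_0$.

Choose $t_0,\ldots,t_{n+1}\in k_\nu$ with $\Tr_0t_m=\tau_m$. Let $B$ be
spanned by the $t_m$ and the coordinates of $h_{\nu+1}\mm_0$. We claim that
these $n+2g+2$ elements are linearly independent modulo $A_\nu$, and that
\begin{equation}\label{eq:B}
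 (A_\nu+B)\cap k_0\subset\widehat A_{\nu+1}.
\end{equation}
For $\nu=0$ this follows from (G1). Let $\nu\geq1$, and suppose that
$a+\sum\epsilon_mt_m+b\in k_0$, where $a\in A_\nu$, $\epsilon_m\in\F_2$, and
$b$ is a combination of the coordinates of $h_{\nu+1}\mm_0$. Applying
$\Tr_0$ gives $\sum\epsilon_m\tau_m\in A_0$, so all $\epsilon_m$ vanish by
(G1). Then $a\in\widehat A_\nu$ by (b), which proves \eqref{eq:B}. If the sum
is zero, (G1) shows that the combination $b$ is trivial. This proves the
claim.

We next choose the point. Take prime elements $\pi_1,\ldots,\pi_{n+1}$ of
$K_\nu$ outside $S_\nu$, with $\lambda(\pi_m)=t_m$ and with $\pi_m\equiv1$
modulo the odd primes in $S_\nu$. Let $\pi$ be their product. In the
completion at $v$, choose a unit $w$ in the square class of $\varepsilon$
with $\bar w=u_{\nu+1}^2$, and write $\xi_0(2w)=a_0+2\eta$. Then
$\bar\eta=h_{\nu+1}\neq0$. Choose a unit $r_0$ such that
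$\lambda\bigl(r_0(a_0-a_1+2\eta)\bigr)=t_0$, and put $s_0=\eta r_0/\pi$.

Apply Theorem~\ref{thm:kai} over $K_\nu$ to the forms
\[
 s,\qquad\rho_i=(a_0-a_i)r+2\pi s\quad(1\leq i\leq2g+1),
\]
with $(r,s)\equiv(r_0,s_0)\pmod8$. They are pairwise nonproportional, and
they take unit values at $v$. Modulo an odd prime not dividing $\pi$, none
vanishes at $(0,1)$. Modulo a prime dividing $\pi$, none vanishes at
$(1,1)$. So all of them are prime elements for pairs $(r,s)$ giving
infinitely many values of
\[
 x=a_0+2\pi s/r.
\]
For such a pair,
\[
 c=s\,\pi\prod_{i\geq1}\rho_i=r^{2g+2}f(x)/2.
\]
Since $\pi s/r\equiv\eta\pmod8$, we have $f(x)/2\equiv w\pmod8$. So $c$ has
the square class of $\varepsilon$ at $v$. Over $K_{\nu+1}=K_\nu(\sqrt c)$
there is a point $P_{\nu+1}=D_0(y_{\nu+1})$ with first coordinate $x$ and
with $\bar y_{\nu+1}=u_{\nu+1}$.

We have $\lambda(\rho_1)=t_0$, and for $i\geq2$,
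\[
 \lambda(\rho_i)\equiv t_0+h_{\nu+1}(\mu_{0i}+\mu_{01})\pmod{A_\nu}.
\]
So the $\lambda(\pi_m)$ and $\lambda(\rho_i)$ form a basis of
$(A_\nu+B)/A_\nu$, and $\lambda(s)$ is their sum. In particular, the prime
elements $s,\pi_m,\rho_i$ have distinct nonzero images in $k_\nu/A_\nu$. They
are therefore pairwise nonassociate and lie outside $S_\nu$.
Lemma~\ref{lem:up} applies with $\varpi_0=s$. It gives (a) for $\nu+1$, and
\begin{equation}\label{eq:fixed}
 A_{\nu+1}\cap k_\nu\subset A_\nu+B.
\end{equation}
With \eqref{eq:B} this gives (b).

For (c), let $h\in k_{\nu+1}$ satisfy $h\mm_j\in(A_{\nu+1}+k_0)^{2g}$. Let
$h'$ be its trace to $k_\nu$. The coordinates of $h'\mm_j$ lie in
$\Tr_{k_{\nu+1}/k_\nu}A_{\nu+1}\subset A_\nu$. By (c) and (b) for $\nu$, we
have $h'\in k_0$ and $h'\mm_j\in\widehat A^{2g}$. So $h'\in H_j$ by (G2). By
the last assertion of Lemma~\ref{lem:up}, the coordinates of $h'\mm_j$ are
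orthogonal to $t_1,\ldots,t_{n+1}$. By \eqref{eq:projection}, they are
orthogonal in $k_0$ to $\tau_1,\ldots,\tau_{n+1}$. Now (G3) gives $h'=0$.

Thus $h\in k_\nu$, which is enough if $\nu=0$. For $\nu\geq1$,
\eqref{eq:fixed} shows that
\[
 h\mm_j\in\sum_mt_m\cc_m+(A_\nu+k_0)^{2g},\qquad\cc_m\in\F_2^{2g}.
\]
Applying $\Tr_0$ gives $(\Tr_0h)\mm_j\in\sum\tau_m\cc_m+A_0^{2g}$. By (G2),
$\Tr_0h\in H_j$. So the coordinates of $(\Tr_0h)\mm_j$ lie in the span of the
coordinates of the $h_l\mm_0$. By (G1), all $\cc_m$ vanish. Property (c) for
$\nu$ now gives $h\in k_0$.
\end{proof}

\section{Proof of the density theorem and consequences}\label{sec:proofs}

We combine the criterion with the construction, and then return to arbitrary
curves.

\subsection{Pointed hyperelliptic curves}

\begin{theorem}\label{thm:density}
Let $(X;P_1,\ldots,P_n)$ and $K=K_n$ be as in
Proposition~\ref{prop:tower}. Then
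\[
 X(K)=\{W_0,\ldots,W_{2g+1}\}\cup\{P_l,\iota P_l:1\leq l\leq n\},
\]
and $X(K)\to\Sec_K(\Delta)$ is a bijection. The classes $P_l-\iota P_l$ are
linearly independent in $J(K)$, and $\End(J_{\bar K})=\Z$. With $K_0$ fixed,
the pointed curves obtained in this way are Zariski dense in $\cH_{g,n}$.
\end{theorem}

\begin{proof}
Suppose that $h\mm_j+z^2\mm'\in A_n^{2g}$, with $h\in k_n$ and $z\in Z_j$.
The vector $z^2\mm'$ has coordinates in $k_0$. So $h\in k_0$ by
Proposition~\ref{prop:tower}(c), and the whole vector lies in
$\widehat A^{2g}$ by (b). By (G2), $z=0$ and $h\in H_j$. Thus $A_n$ is
transverse, and Proposition~\ref{prop:criterion} applies. Every section
class comes from one of the listed points. The map $X(K)\to\Sec_K(\Delta)$ is
injective, so there are no other rational points.

The logarithm of $P_l-\iota P_l$ is $2L_0(y_l)$. The vectors $L_0(y_l)$
reduce to $u_l\bar\vv_0$, and these are linearly independent over $\F_2$. So
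the classes are independent.

At the prime $a_i-a_{i+1}$, the curve has exactly one node. By the
Picard--Lefschetz formula, inertia acts on $V_2J$ through nontrivial
transvections. Their vanishing cycle $\delta_i\in T_2J$ reduces to
$W_i-W_{i+1}\in J[2]$. The $\delta_i$ span $V_2J$, and consecutive ones have
nonzero Weil pairing, since both statements hold modulo $2$. An endomorphism
of $J_{\bar K}$ commutes with a nontrivial power of each transvection. So
every $\delta_i$ is an eigenvector, and consecutive ones have the same
eigenvalue. The endomorphism is therefore an integer.

Finally, the possible tuples $(a_i)$ are Zariski dense, and each $x(P_l)$ can
take infinitely many values once the earlier choices are made. So the tuples
$(a_0,\ldots,a_{2g+1},x(P_1),\ldots,x(P_n))$ are Zariski dense in
$\bA^{2g+2+n}$. The variety parametrizing the curves \eqref{eq:curve} with
$n$ distinct affine points is geometrically irreducible, is quasi-finite
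over this affine space, and dominates $\cH_{g,n}$. This proves density.
\end{proof}

As $[K:\Q]=2^n[K_0:\Q]$, this is part (A) of the main theorem. Part (B) is
Theorem~\ref{thm:comparison}.

\subsection{Chabauty--Kim at a single prime}

For a curve $X/\Q$ with a rational point, let $X(\Q_\ell)_\infty$ be its
Chabauty--Kim locus, as in \cite{BKL}. Kim's conjecture predicts that this
locus equals $X(\Q)$. Retain the notation $S$ and $V_r$ of
Section~\ref{sec:comparison}.

\begin{corollary}\label{cor:kim}
Suppose that for one prime $\ell$ of good reduction we have
$X(\Q_\ell)_\infty=X(\Q)$, and that
$H^1(G_S,V_r)\to H^1(G_{\Q_\ell},V_r)$ is injective for all $r\geq1$. Then
the section conjecture holds for $X/\Q$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:local} and the real section conjecture, every section is
locally geometric. Its local point at $\ell$ lies in $X(\Q_\ell)_\infty$ by
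\cite[\S2]{BKL}. Apply Proposition~\ref{prop:one-place}(ii).
\end{proof}

\begin{remark}
The injectivity hypothesis in the corollary is of Leopoldt type. It forces
the Mordell--Weil rank to be at most $g$, and we do not know how to verify it
for a general curve. In Theorem~\ref{thm:density} its role is played by
admissibility. We could arrange admissibility because the discriminant of a
split hyperelliptic curve is a product of linear forms in the roots. We have
no substitute for this on $\cM_{g,n}$ when $g\geq3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BKL} L.~A. Betts, T.~Kumpitsch, and M.~L\"udtke,
\emph{Chabauty--Kim, finite descent, and the Section Conjecture for locally
geometric sections}, arXiv:2305.09462.

\bibitem{BS} L.~A. Betts and J.~Stix, \emph{Galois sections and $p$-adic
period mappings}, Ann. of Math. \textbf{201} (2025), 79--166.

\bibitem{Carlitz} L.~Carlitz, \emph{A theorem on permutations in a finite
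field}, Proc. Amer. Math. Soc. \textbf{11} (1960), 456--459.

\bibitem{GJ} G.~Gras and J.-F. Jaulent, \emph{Sur les corps de nombres
r\'eguliers}, Math. Z. \textbf{202} (1989), 343--365.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hain} R.~Hain, \emph{Rational points of universal curves},
J. Amer. Math. Soc. \textbf{24} (2011), 709--769.

\bibitem{Hoshi} Y.~Hoshi, \emph{Existence of nongeometric pro-$p$ Galois
sections of hyperbolic curves}, Publ. Res. Inst. Math. Sci. \textbf{46}
(2010), 829--848.

\bibitem{Kai} W.~Kai, \emph{Linear patterns of prime elements in number
fields}, arXiv:2306.16983.

\bibitem{KM} P.~Koymans and A.~Morgan, \emph{Constructing Jacobians of
rank~1}, arXiv:2509.24937.

\bibitem{KP} P.~Koymans and C.~Pagano, \emph{Hilbert's tenth problem via
additive combinatorics}, arXiv:2412.01768.

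\bibitem{Labute} J.~Labute, \emph{On the descending central series of groups
with a single defining relation}, J. Algebra \textbf{14} (1970), 16--23.

\bibitem{LW} M.~Luo and T.~Watanabe, \emph{The section conjecture for generic
pointed curves}, arXiv:2610.24986.

\bibitem{McConnel} R.~McConnel, \emph{Pseudo-ordered polynomials over a
finite field}, Acta Arith. \textbf{8} (1963), 127--151.

\bibitem{Mochizuki} S.~Mochizuki, \emph{Absolute anabelian cuspidalizations
of proper hyperbolic curves}, J. Math. Kyoto Univ. \textbf{47} (2007),
451--539.

\bibitem{Movahhedi} A.~Movahhedi, \emph{Sur les $p$-extensions des corps
$p$-rationnels}, Math. Nachr. \textbf{149} (1990), 163--176.

\bibitem{OpenAI} OpenAI, \emph{The $p$-adic section conjecture}, preprint,
September 2026, \url{https://github.com/openai/math}.

\bibitem{PS} B.~Poonen and M.~Stoll, \emph{Most odd degree hyperelliptic
curves have only one rational point}, Ann. of Math. \textbf{180} (2014),
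1137--1166.

\bibitem{Porowski} W.~Porowski, \emph{Families of curves separating points},
arXiv:2607.27746.

\bibitem{ST} M.~Sa\"idi and A.~Tamagawa, \emph{A refined version of
Grothendieck's anabelian conjecture for hyperbolic curves over finite
fields}, arXiv:1708.08773.

\bibitem{StollDescent} M.~Stoll, \emph{Finite descent obstructions and
rational points on curves}, Algebra Number Theory \textbf{1} (2007),
349--391.

\bibitem{StollChabauty} M.~Stoll, \emph{Chabauty without the Mordell--Weil
group}, in Algorithmic and Experimental Methods in Algebra, Geometry, and
Number Theory, Springer, 2017, 623--663.

\bibitem{Tamagawa} A.~Tamagawa, \emph{The Grothendieck conjecture for affine
curves}, Compositio Math. \textbf{109} (1997), 135--194.

\bibitem{Wingberg} K.~Wingberg, \emph{Galois groups of local and global
type}, J. Reine Angew. Math. \textbf{517} (1999), 223--239.

\bibitem{Fermat} \emph{The section conjecture for projective Fermat curves
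over the rational numbers}, arXiv:2612.37200.

\end{thebibliography}
\end{document}
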